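# Local connectivity of the Julia sets of Newton maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of the Newton map of a polynomial of any degree is locally connected, provided that the map has no Siegel disk. Cremer cycles and infinite renormalizations are allowed. More generally, for every Newton map and every polynomial, the Fatou components in attracting and parabolic basins have diameters tending to zero. This proves a conjecture of Zeng for all components except the preimages of Siegel disks.

## 1. Introduction

To find the roots of a polynomial $p$ by Newton's method, one iterates the *Newton map*
$$f(z)=z-\frac{p(z)}{p'(z)}.$$
The points attracted to a given root form a *root basin*. Its component containing the root is the *immediate* root basin. The Julia set $J(f)$ is the common boundary of the root basins. It is a quasicircle when $p$ has two distinct roots, so we assume that there are at least three.

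Shishikura [Sh] proved that $J(f)$ is connected. Roesch [Ro] discovered that, in degree three, $J(f)$ can be locally connected while containing a copy of a quadratic Julia set that is not. She conjectured local connectivity for cubic Newton maps in general. Drach and Schleicher [DS] suggested that it may hold in every degree.

By Whyburn's criterion [Wh], a connected Julia set is locally connected if and only if two conditions hold:

- every Fatou component has locally connected boundary;
- for every $\varepsilon>0$, only finitely many Fatou components have diameter greater than $\varepsilon$.

Wang, Yin and Zeng [WYZ] established the first condition for the root basins of all Newton maps; see also [DS]. This paper concerns the second condition. Call a Fatou component *non-Siegel* if no iterate maps it onto a Siegel disk. Our main result is the following.

**Theorem 1.1.** *Let $f$ be a Newton map and let $\varepsilon>0$. Only finitely many non-Siegel Fatou components of $f$ have spherical diameter greater than $\varepsilon$. If $f$ has no Siegel disk, then $J(f)$ is locally connected.*

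Newton maps have polynomial-like restrictions, so the same question must be answered for polynomials.

**Theorem 1.2.** *Let $P$ be a polynomial of degree at least two and let $\varepsilon>0$. Only finitely many non-Siegel Fatou components of $P$ have diameter greater than $\varepsilon$.*

Zeng [Ze] proved both theorems for maps without irrationally neutral cycles, and conjectured Theorem 1.2 for all Fatou components. Earlier, [DS, Corollary 1.2] stated local connectivity under hypotheses on the renormalizations which include the conclusion of Theorem 1.2. Zeng observes that the argument there does not seem to discuss the components of root basins attached to a small Julia set with a Cremer point.

These components are the main difficulty. They have infinite hyperbolic diameter in the complement of the small Julia set. Critical orbits may accumulate at their points of attachment, and there may be no pair of periodic rays cutting the small Julia set.

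We resolve this with a stability theorem. Say that $P$ is *backward stable at $x$* if for every $\varepsilon>0$ there is $\delta>0$ such that all components of $P^{-n}(D(x,\delta))$, $n\ge0$, have diameter less than $\varepsilon$.

**Theorem 1.3.** *Let $P$ be a polynomial with connected Julia set, and let $x$ be a non-periodic point. Assume that $x$ is eventually mapped to a repelling or parabolic cycle, or that $x$ lies on the boundary of a bounded non-Siegel Fatou component. Then $P$ is backward stable at $x$.*

Nothing is assumed about critical orbits or rotation numbers. The proof builds puzzle pieces whose boundaries pass through hedgehogs, the invariant continua introduced by Pérez-Marco [PM]. We control the hedgehogs using the a priori bounds in the preprints [DL, DLZ]. Those bounds require all critical points to lie on the boundary of one Siegel disk. We pass to arbitrary polynomials by a maximum principle, suggested by the theorem of Buff, Chéritat and Roesch [BCR] on conformal radii.

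**Organization of the paper.** Section 2 states the results that we quote.

In Section 3 we prove the maximum principle. We deduce that a polynomial is injective on a limit $H$ of Siegel disks of nearby polynomials.

In Section 4 we study $H$ and join it to infinity by a chain of its preimages.

In Section 5 we use these chains to cut out small neighborhoods of repelling and parabolic points.

In Section 6 we prove Theorem 1.3, and in Section 7 we deduce Theorems 1.2 and 1.1.

**Notations.**

- $P$ is a polynomial of degree $d\ge2$, with filled Julia set $K$, Julia set $J$, Green function $G$ and set of finite critical points $\mathrm{Crit}$. A point is *precritical* if its orbit meets $\mathrm{Crit}$.
- A *hole* of a compact set $X\subset\mathbb C$ is a bounded component of $\mathbb C\setminus X$. The *hull* $\widehat X$ is the union of $X$ and its holes. The set is *full* if it has no holes.
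- A *pullback* of $V$ of *order* $n\ge0$ is a component of $P^{-n}(V)$.
- $X\Subset V$ means that $\overline X$ is a compact subset of $V$. Limits of compact sets are Hausdorff limits.

## 2. Preliminaries

This section lists the results on which the proof depends. We also use the classical theory in [Mi], including Sullivan's theorem, the snail lemma, the flower theorem and the landing theorems for periodic rays.

**Theorem 2.1** ([RY]). *Every bounded non-Siegel Fatou component of a polynomial is a Jordan domain.*

Let $U$ be such a component with $P(U)=U$. Then $P|_{\overline U}$ is conjugate to a Blaschke product, and $P|_{\partial U}$ is topologically conjugate to $z^k$ with $k\ge2$. A periodic point of $\partial U$ which does not attract $U$ is repelling for the Blaschke product. It is therefore the endpoint of an arc $\gamma\subset U$ with $P^\ell(\gamma)\supset\gamma$. By the snail lemma, all periodic points of $\partial U$ are repelling or parabolic.

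**Theorem 2.2** ([KS, QY]). *Let $V_1,\dots,V_s\Subset V$ be bounded simply connected domains, with the $V_j$ disjoint. Let $R:\bigcup V_j\to V$ be holomorphic and proper on each $V_j$. Then every component of the non-escaping set of $R$ is a point or is preperiodic.*

For filled Julia sets of polynomials this is the solution of the Branner–Hubbard conjecture. The version above follows by straightening [DH].

**Theorem 2.3** ([BFMOT, §7.5]). *Assume that $J$ is connected. Let $X\subset J$ be a non-degenerate continuum with $P(X)\subset X$. Then $\widehat X$ contains an invariant parabolic Fatou component, or a fixed point at which no fixed external ray lands.*

**Theorem 2.4** (Shishikura, Zhang [Zh]). *An invariant Siegel disk of a polynomial, with rotation number of bounded type, is a quasidisk whose boundary contains a critical point. Its dilatation is bounded in terms of the degree and the rotation number.*

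A polynomial $g$ with such a Siegel disk $\Delta(g)$ centered at $0$ is called *Zakeri* if all its finite critical points lie on $\partial\Delta(g)$. The next theorem is due to Dudko and Lyubich for $d=2$, and to Dudko, Luo and Zhang for $d\ge3$.

**Theorem 2.5** ([DL], [DLZ, Theorem A and §1.4]). *Consider monic Zakeri polynomials of degree $d$ whose rotation numbers have partial quotients eventually equal to $1$.*

1. *For each such $g$, the set $\overline{\Delta(g)}$ lies in a closed quasidisk on which $g$ is injective. The dilatation of this quasidisk is bounded in terms of $d$.*
2. *Suppose that such polynomials $g_k$ converge to a polynomial $g$ with irrational rotation number, and that $\overline{\Delta(g_k)}\to H_g$. Then $g$ is injective on $H_g$, its mother hedgehog.*

Finally we recall two facts about hyperbolic diameters in simply connected domains. The first is Koebe's theorem; for the second, see [CJY].

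**(D1)** If $Y$ has hyperbolic diameter at most $R$ in $V$, then $\operatorname{dist}(Y,\partial V)\ge c(R)\operatorname{diam}Y$, with $c(R)>0$.

**(D2)** Let $g:W\to V$ be proper of degree at most $m$, and let $Y\subset W$ be connected. If $g(Y)$ has hyperbolic diameter at most $R$ in $V$, then the hyperbolic diameter of $Y$ in $W$ is bounded in terms of $R$ and $m$.

## 3. A maximum principle for Siegel disks

In this section we extend Theorem 2.5(2) to polynomials with arbitrary critical orbits.

### 3.1. Reduction to Zakeri polynomials

Fix a multiplier $\lambda$ with rotation number of bounded type. For $u\in\mathbb C^{d-1}\setminus\{0\}$, define $g_u$ by
$$g_u(0)=0,\qquad g_u'(z)=\lambda\prod_{j=1}^{d-1}(1-u_jz).$$
Its marked critical points are $c_j=1/u_j\in\widehat{\mathbb C}$. We have $g_{su}(z)=g_u(sz)/s$.

Let $\Delta_u$ be the Siegel disk of $g_u$, and let $\phi_u(\zeta)=\sum a_m(u)\zeta^m$ be the linearizing series with $a_1=1$. The $a_m$ are polynomials in $u$. If $r(u)$ is the radius of convergence, then $\phi_u$ extends to a homeomorphism from $\overline{D(0,r(u))}$ onto $\overline{\Delta_u}$.

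The number $r(u)$ and the map $\zeta\mapsto\phi_u(r(u)\zeta)$ on $\overline{\mathbb D}$ depend continuously on $u$; compare [BCR]. To see this, let $u_n\to u$. By Siegel's theorem, the $\Delta_{u_n}$ contain a fixed disk about $0$. They lie inside a fixed large circle, because $g_{u_n}$ maps that circle to its exterior. By Theorem 2.4 their parametrizations are equicontinuous. Any limit parametrizes a rotation domain of $g_u$ with a critical point on its boundary, and this domain must be $\Delta_u$.

In particular, the condition $c_j\in\partial\Delta_u$ is closed. Also, the continuous function $-\log r=\limsup\frac1m\log|a_m|$ is plurisubharmonic.

**Proposition 3.1.** *Let $\Psi$ be plurisubharmonic on $\{(u,z,w):z,w\in\Delta_u\}$, with $e^\Psi$ continuous and $\Psi(su,z/s,w/s)=\Psi(u,z,w)$. Then the supremum of $\Psi$ is unchanged if $g_u$ is required to be a Zakeri polynomial of degree $d$.*

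*Proof.* The set $S=\{u:r(u)=1\}$ is compact and meets every line through the origin. Fix $\rho<1$, and for $u\in S$ put
$$M(u)=\max_{|\zeta|,|\omega|\le\rho}\exp\Psi\big(u,\phi_u(\zeta),\phi_u(\omega)\big).$$
This function is continuous, and it is subharmonic along holomorphic disks contained in $S$. Let $a$ maximize $M+\varepsilon\|u\|^2$ on $S$. It suffices to show that all $c_j$ lie on $\partial\Delta_a$, and then to let $\varepsilon\to0$ and $\rho\to1$.

The function $\Phi=M+\varepsilon\|u\|^2-\frac\varepsilon2\|u-a\|^2$ attains its maximum on $S$ only at $a$. It has no local maximum along a non-constant holomorphic disk in $S$. Suppose that $c_{d-1}\notin\partial\Delta_a$. For small $\eta>0$, we then have $c_{d-1}\notin\partial\Delta_u$ throughout
$$N=\{u\in S:\Phi(u)>\Phi(a)-\eta\}.$$

*Step 1: choice of a subvariety.* Consider the irreducible algebraic cones $\Sigma\subset\mathbb C^{d-1}$ which meet $N$, and on which at least $\operatorname{codim}\Sigma$ of the points $c_1,\dots,c_{d-2}$ are always preperiodic. Here $\infty$ counts as a fixed point. The whole space is such a cone. Choose one of least dimension.

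At a point of $\Sigma\cap N$, one of $c_1,\dots,c_{d-2}$ lies on $\partial\Delta_u$ and so has infinite orbit. Hence $\operatorname{codim}\Sigma\le d-3$, that is, $\dim\Sigma\ge2$. Let $b\in N$ maximize $\Phi$ on $\Sigma\cap S$. Choose a holomorphic disk $u(t)$ in $\Sigma$ with $u(0)=b$, not contained in the line $\mathbb Cb$.

*Step 2: normality.* Let $c_j\in\partial\Delta_b$. Suppose that $g_u^m(c_j)=g_u^n(c_j)$ at $u(t)$, with $m\ne n$ and $t$ small. This relation defines a homogeneous hypersurface not containing $\Sigma$. A component of its intersection with $\Sigma$ contains $r(u(t))u(t)\in N$. That component is a cone of smaller dimension as in Step 1, which is impossible.

So for small $t$ the orbit of $c_j$ avoids a holomorphically moving repelling cycle of period at least three. By Montel's theorem, the functions $t\mapsto g_{u(t)}^k(c_j)$ form a normal family. They are bounded at $t=0$, hence locally bounded. Shrink the disk so that this holds on all of it for every $c_j\in\partial\Delta_b$, and so that no other critical point meets $\partial\Delta_{u(t)}$.

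*Step 3: a holomorphic disk in $S$.* By Theorem 2.4, one of these $c_j$ lies on $\partial\Delta_{u(t)}$ for all $t$ in a non-empty open set $O$. On $O$, write $c_j=\phi_u(\xi)$ with $|\xi|=r(u)$. By equidistribution,
$$\frac1n\sum_{k<n}\lambda^{-mk}g_u^k(c_j)\longrightarrow a_m(u)\xi^m\qquad(m\ge1).$$
By Vitali's theorem the averages converge on the whole disk. The case $m=1$ extends $\xi$ holomorphically, and the other identities persist. So $a_m\xi^m$ is bounded in $m$ for each $t$, which gives $|\xi|\le r$.

The subharmonic function $\log|\xi|-\log r$ is thus nonpositive and vanishes on $O$. Hence it vanishes identically. Then $t\mapsto\xi(t)u(t)/\xi(0)$ is a non-constant holomorphic disk in $\Sigma\cap S$ through $b$. This contradicts the choice of $b$. $\square$

### 3.2. Injectivity in the limit

Suppose that $P(0)=0$ and $P'(0)=e^{2\pi i\theta}$, with $\theta$ irrational. Let $\theta_n$ have the same first $n$ partial quotients as $\theta$, followed by ones. Put
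$$P_n=e^{2\pi i(\theta_n-\theta)}P,$$
and let $\Delta_n$ be the Siegel disk of $P_n$. Passing to a subsequence, we may assume that one critical point $c$ lies on every $\partial\Delta_n$, and that $\overline{\Delta_n}$ converges to a continuum $H$. Then $0,c\in H$ and $P(H)=H$. A Siegel disk contains no critical point, so $H$ meets $J$.

**Proposition 3.2.** *The map $P:H\to H$ is a homeomorphism.*

*Proof.* For a polynomial $g$ with Siegel disk $\Delta$ centered at $0$, put
$$Q(z,w)=\frac{g(z)-g(w)}{g'(0)(z-w)}.$$
This function has no zero on $\Delta\times\Delta$. Let $L=\log Q$, with $L(0,0)=0$. It is symmetric and invariant under linear conjugacy.

*Step 1: estimates for Zakeri polynomials.* Let $g$ be a monic Zakeri polynomial of degree $d$ and rotation number $\theta_n$. Its filled Julia set is connected, so it lies in $\overline{D(0,4)}$. These polynomials therefore form a bounded family. Their critical points are bounded away from $0$, since their product has modulus $1/d$.

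Theorem 2.5(2) and compactness give two facts, uniformly in $g$.

(a) For large $n$, the number $|Q(0,w)|$ is bounded below on $\Delta$.

(b) For each $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, $|Q(z,w)|<\delta$ implies $|z-w|<\varepsilon$.

Let $D$ be the interior of the quasidisk in Theorem 2.5(1). Quasidisks are uniform domains. So there is $a=a(d)$ such that $0$ is joined to any $z\in\Delta$ by a curve $\gamma\subset D$ of length $\ell\le4a$ with
$$\operatorname{dist}(\gamma(s),\partial D)\ge\min(s,\ell-s)/a,$$
where $s$ is arclength. Let $b\notin D$ and $|b|\le4$. On the first half of $\gamma$,
$$|\gamma(s)-b|\ge\max(s/a,\,|b|-s)\ge\frac{s+|b|}{2a+1}.$$
The second half is similar. Hence, with constants independent of $g$ and $n$,
$$\int_\gamma\frac{|d\zeta|}{|\zeta-b|}\le C\log\frac C{|b|}+C\log\frac C{|z-b|}.$$

For $w\in\Delta$, the $d-1$ roots of $Q(\cdot,w)$ lie in the filled Julia set and outside $D$. Summing over them, we get
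$$|L(z,w)-L(0,w)|\le C'\big(C'-\log|Q(0,w)|-\log|Q(z,w)|\big).$$
Taking $w=0$ and using (a) shows that $L(z,0)$ is bounded. By symmetry so is $L(0,w)$. Therefore $|L|\le C''(C''-\operatorname{Re}L)$. For a suitable constant $A$, the function $\Lambda=A-L$ thus satisfies
$$\operatorname{Re}\Lambda\ge1,\qquad|\operatorname{Im}\Lambda|\le A\operatorname{Re}\Lambda.\tag{3.1}$$

*Step 2: passage to all polynomials.* Apply Proposition 3.1 to $-\operatorname{Re}\Lambda$ and to $\pm\operatorname{Im}\Lambda-A\operatorname{Re}\Lambda$. It shows that (3.1) holds for every $g_u$ of rotation number $\theta_n$, with $n$ large. Choose $q>1$ with $q\arctan A<\pi/2$. There is $\kappa>0$ such that
$$\kappa(\operatorname{Re}\Lambda)^q\le\operatorname{Re}(\Lambda^q)\le\kappa^{-1}(\operatorname{Re}\Lambda)^q.$$

Suppose that distinct points $z_*,w_*\in H$ have the same image. Choose $z_n,w_n\in\Delta_n$ converging to them. Then $M_n=\operatorname{Re}\Lambda(z_n,w_n)$, computed for $P_n$, tends to infinity. For $T>0$, consider the plurisubharmonic function
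$$\Psi=\log\big(\|u\|\,|z-w|\big)+T\left[\frac{\operatorname{Re}\Lambda}{M_n}-\frac\kappa2\,\frac{\operatorname{Re}(\Lambda^q)}{M_n^q}\right].$$
The bracket is at most $\operatorname{Re}\Lambda/M_n$. It is also at most $B=\max_{s\ge0}(s-\kappa^2s^q/2)$. At $(P_n,z_n,w_n)$ it is at least $1/2$.

We bound $\Psi$ on monic Zakeri polynomials. By (b), there is $M$ such that $\operatorname{Re}\Lambda\ge M$ implies $|z-w|\le e^{-TB}$ for large $n$. If $\operatorname{Re}\Lambda<M$, the second term of $\Psi$ is at most $TM/M_n\le1$ for large $n$. In both cases $\Psi\le C_0$, where $C_0$ does not depend on $T$.

By Proposition 3.1, the same bound holds at $(P_n,z_n,w_n)$. All $P_n$ have the same parameter $u$, so
$$\log\big(\|u\|\,|z_*-w_*|\big)+T/2\le C_0.$$
This is false for large $T$. $\square$

## 4. Hedgehogs and bubble rays

From here to the end of Section 6, we assume that $J$ is connected. In this section we keep the notation of §3.2 and prepare $H$ for use in the boundary of a puzzle piece.

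### 4.1. Rotation and separation

**Lemma 4.1.** *Let $w\in H$ and $(P^\ell)'(w)\ne0$. In a fixed neighborhood of $w$, we have $P^{-\ell}(H)=H$, and $P_n^{-\ell}(\overline{\Delta_n})=\overline{\Delta_n}$ for large $n$.*

*Proof.* Suppose that the second assertion fails. Along a subsequence there are $z_n\to w$ and $z_n'\in\overline{\Delta_n}$, with $z_n\ne z_n'$ and $P_n^\ell(z_n)=P_n^\ell(z_n')$. Proposition 3.2 forces $z_n'\to w$. This contradicts the injectivity of $P_n^\ell$ near $w$. The first assertion is proved in the same way. $\square$

**Lemma 4.2.** *Let $A\subset\widehat{\mathbb C}$ be a continuum which contains $\infty$ and meets $H$. For each $\ell\ge1$ there is $m$ such that*
$$C=H\cup\bigcup_{k=0}^mP^{-k}(A)$$
*has the following property. Let $w\in H$ satisfy $(P^\ell)'(w)\neq0$ and $P^k(w)\notin A$ for $0\le k\le m+\ell$. If $z$ is close enough to $w$, then no component of $\widehat{\mathbb C}\setminus C$ contains both $z$ and $P^\ell(z)$.*

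*Proof.* Choose $m$ so that the points $-k\theta$, $0\le k\le m$, cut $\mathbb R/\mathbb Z$ into arcs shorter than $\frac12\operatorname{dist}(\ell\theta,\mathbb Z)$. Parametrize $\partial\Delta_n$ by the angle in the linearizing coordinate.

Choose arcs $A_n$ from $\partial\Delta_n$ to $\infty$, otherwise disjoint from $\overline{\Delta_n}$, which accumulate only on $A$. Let $t_n$ be the angle at which $A_n$ starts. Lift $A_n$ by $P_n^k$ to an arc $A_n^k$ starting at the angle $t_n-k\theta_n$. This arc ends at $\infty$ and meets $\overline{\Delta_n}$ only at its first point. As $n\to\infty$, the arcs $A_n^k$ accumulate only on $P^{-k}(A)$.

Take a disk $N$ about $w$ as in Lemma 4.1. Make it so small that $\overline N$ and $P^\ell(\overline N)$ avoid $P^{-k}(A)$ for $k\le m$. Suppose that $z\in N$ is joined to $P^\ell(z)$ outside $C$. For large $n$, a path $\gamma$ then joins $z$ to $P_n^\ell(z)$ outside $\overline{\Delta_n}\cup\bigcup_{k\le m}A_n^k$.

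Let $\sigma\subset N$ be a segment from $z$ which meets $\overline{\Delta_n}$ only at its endpoint, of angle $s$. By Lemma 4.1, $P_n^\ell(\sigma)$ meets $\overline{\Delta_n}$ only at the angle $s+\ell\theta_n$. So the path $\sigma\cup\gamma\cup P_n^\ell(\sigma)$ joins these two angles outside $\Delta_n$, and it avoids all the $A_n^k$.

By the choice of $m$, each of the two arcs of $\partial\Delta_n$ between these angles contains the first point of some $A_n^k$. The two lifts meet at $\infty$, so their union meets our path. This is a contradiction. $\square$

If $A\cap H$ is finite, the hypothesis on $w$ excludes only finitely many points.

**Proposition 4.3.** *The continuum $H$ is full. It contains no attracting, repelling or parabolic periodic point.*

*Proof.* A neighborhood of an attracting periodic point lies in an attracting basin of $P_n$ for large $n$. So it misses $H$.

Suppose that $y\in H$ is a repelling or parabolic periodic point. Let $\ell$ be the period of an external ray landing at $y$. Let $A$ be an arc from $\infty$ which meets $\widehat H$ only at its endpoint, chosen outside the cycle of $y$. If $z$ lies on the ray and is close to $y$, the ray joins $z$ to $P^\ell(z)$ outside the set $C$ of Lemma 4.2. This is impossible.

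Now suppose that $H$ has a hole $\Omega$. Holes lie in the Fatou set, so some $P^k(\Omega)$ lies in a periodic Fatou component $U$. We have $P^k(\Omega)\subset\widehat H$. By Lemma 4.1, applied at a suitable point of $\partial\Omega$, we also have $P^k(\Omega)\not\subset H$. Hence $U$ contains a hole $\Omega'$.

If $U\cap H=\emptyset$, then $\Omega'=U$. Otherwise $U$ is a Siegel disk by the first part of the proof, and $U\cap H$ is rotation invariant. In both cases $P^\ell(\Omega')=\Omega'$ for some $\ell\ge1$. An arc $A$ as above misses the interior of $\widehat H$, so its preimages miss $\Omega'$. Lemma 4.2, applied at a suitable point of $\partial\Omega'$, gives a contradiction. $\square$

### 4.2. Joining the hedgehog to infinity

Chains of preimages of a Siegel disk, now called bubble rays, go back to Petersen [Pe]. We need one chain of preimages of $H$ that lands. To find it, we count inverse branches as in [Ly] and close up a typical chain as in [PZ].

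**Proposition 4.4.** *Let $\beta$ be a fixed point of $P$. There is a continuum $A$ with the following properties.*

1. *$A$ consists of $\infty$, a periodic external ray, its landing point $p\ne\beta$, and points which are eventually mapped into $H$.*
2. *$A\cap H$ is a non-empty finite set of precritical points.*
3. *$H\cup\bigcup_{k\ge0}P^k(A)$ is compact.*

*Proof.* *Step 1: a binary tree of continua.* By Lemma 4.1, the set
$$H'=\big(P^{-1}(H)\setminus H\big)\cup(H\cap\mathrm{Crit})$$
is compact. Put $H_k=P^{-k}(H')$. The sets $H,H_0,H_1,\dots$ meet pairwise in finite sets of precritical points.

Every finite union of the $H_k$ is full. Indeed, $P^{-m}(H)=H\cup H_0\cup\dots\cup H_{m-1}$ is full. A hole of a partial union would be covered by the remaining sets, and so would have finite boundary.

Some component of $P_n^{-1}(\Delta_n)$ other than $\Delta_n$ has $c$ on its boundary. A subsequential limit of the closures of these components is a continuum $B\ni c$ with $P(B)=H$. By Lemma 4.1, $B\subset H'$.

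Since $H$ contains no periodic critical point, each critical orbit visits $H'$ only finitely many times. Choose $a$ larger than all these times. Then no critical orbit meets $H_k$ for $k\ge a$. Let $o\in H$ be the point with $P^a(o)=c$, and let $X$ be the component of $H_a\cup H_{2a+1}$ containing $o$. It is a full continuum which avoids all critical orbits.

Put $F=P^{2a+2}$. We claim that $X$ contains distinct points $y_1,y_2$ with $F(y_1)=F(y_2)=o$. Let $X'$ be the component of $P^{-a}(B)$ containing $o$. Since $P^{a+1}(X')=H\ni o$, some component $X''$ of $P^{-a-1}(X')$ meets $X'$. Both lie in $X$, and $F$ maps each onto $H$. Choose preimages $y_1\in X'$ and $y_2\in X''$ of $o$. If they were equal, then $P^{2a+1}(y_1)\in H\cap H'$ would be critical, and $o$ would be a critical value. This proves the claim.

For each word $w$ in the letters $1,2$, we define a branch $h_w$ of $F^{-|w|}$ near $X$. Let $h_\emptyset$ be the identity, and let $h_{wj}$ be the branch with $h_{wj}(o)=h_w(y_j)$. Put $X_w=h_w(X)$. Induction on the length gives
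$$X_{wj}\cap X_w\ne\emptyset,\qquad F\circ h_{jw}=h_w.$$
Distinct words of equal length give distinct branches. Indeed, the point $h_{wj}(o)$ determines $j$, because $F^{|w|}$ maps it to $y_j$; it then determines $h_w$.

*Step 2: many chains converge.* Let $W$ be a bounded Jordan neighborhood of $X$ containing no critical value of $F^N$. Call $w$ *regular* if $h_w$ extends to $W$. For regular words of equal length, the domains $h_w(W)$ are disjoint and lie in a fixed bounded set. We forbid two kinds of words.

- Non-regular words $jw$ with $w$ regular. Here $h_w(W)$ contains a critical value of $F$. So there are at most $2\deg F$ such words of each length, and none of length at most $N$.
- Regular words of length $m\ge N'$ with $\operatorname{diam}X_w>m^{-2}$. By Koebe's theorem and comparison of areas, there are at most $C(W)m^4$ such words of length $m$.

Let $b_m$ be the number of forbidden words of length $m$. Choose $N$, then $W$, then $N'$, so that $\sum b_m(2/3)^{m-1}\le1/2$. Let $s_m$ count the words of length $m$ without a forbidden subword. By induction (compare [Mil]),
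$$s_{m+1}\ge2s_m-\sum_kb_ks_{m+1-k}\ge\tfrac32s_m.$$
So the one-sided subshift $(\Omega,\sigma)$ of sequences without forbidden subwords has positive entropy.

Write $\omega|m$ for the first $m$ letters of $\omega\in\Omega$. This word is regular, since its shortest non-regular suffix would be forbidden. Hence $X_{\omega|m}$ converges to a point $\pi(\omega)$, uniformly in $\omega$. The map $\pi$ is continuous and satisfies $\pi\circ\sigma=F\circ\pi$. It takes values in $J$, because each $X_w$ meets $J$.

*Step 3: an expanding measure.* Let $\mu$ be an ergodic measure of positive entropy on $\Omega$, and put $\nu=\pi_*\mu$. Atoms of $\nu$ are periodic points in $J$, so the critical points of $F$ have measure zero.

Suppose that $\omega\ne\omega'$, $\sigma\omega=\sigma\omega'$ and $\pi(\omega)=\pi(\omega')$. Then this point is critical, since it is the limit of the distinct points $h_{\omega|m}(o)$ and $h_{\omega'|m}(o)$, which have the same image.

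If $\nu$ had zero entropy, $F$ would be injective on a set of full measure. By the preceding remarks, so would $\sigma$. Then $\mu$ would have zero entropy. Hence $\nu$ has positive entropy, and in particular no atoms.

By Ruelle's inequality, $\nu$ has positive Lyapunov exponent. So along almost every backward orbit, the inverse branches of the iterates of $F$ are defined on a disk about the initial point, and their images shrink to points [PU, Chapter 11].

*Step 4: closing the chain.* Extend $\mu$ to two-sided sequences. By countability, there are a disk $D$ with $\beta\notin2D$, a word $v$ of some length $M$, and a set of positive measure on which the following hold:

- $\omega|M=v$ and $\pi(\omega)\in D$, and $X_{\omega|k}\subset D$ for $k\ge M$;
- the inverse branches along the past of $\omega$ are defined on $2D$, and their images shrink.

By recurrence, we find a sequence in this set with an arbitrarily long past word $w$ such that $w\omega$ is also in the set. The branch $h$ of $F^{-|w|}$ sending $\pi(\omega)$ to $\pi(w\omega)$ then satisfies $h(2D)\Subset2D$. Its fixed point $p\ne\beta$ is a repelling periodic point of $P$.

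The continuum $\{\pi(w\omega)\}\cup\bigcup_{k\ge M}X_{w(\omega|k)}$ is mapped into $D$ by $F^{|w|}$, so it lies in $h(2D)$. Hence $h(X_v)=X_{wv}$. The continuum
$$T=\bigcup_{k=M}^{M+|w|}X_{(w\omega)|k}\subset D$$
contains both $X_v$ and $X_{wv}$, so it meets $h(T)$. Take an external ray $R$ landing at $p$, and set
$$A=\bigcup_{k=0}^MX_{v|k}\ \cup\ \bigcup_{j\ge0}h^j(T)\ \cup\ \{p\}\cup R\cup\{\infty\}.$$

This is a continuum which contains $o$ and satisfies (1). Since $p\notin H$, only finitely many of the sets $h^j(T)$ meet $H$. Each of them, and each $X_{v|k}$, lies in a finite union of the $H_i$. This gives (2). Finally, $F^{|w|}$ maps $h^{j+1}(T)$ onto $h^j(T)$, while $T$ and the $X_{v|k}$ fall into $H$ after finitely many steps. So the union in (3) reduces to a finite union of compact sets. $\square$

## 5. Ends of periodic points are trivial

In this section we cut out small neighborhoods of a repelling or parabolic periodic point $\beta$. In the absence of irrationally neutral cycles, results of this kind are due to Kiwi [Ki].

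After replacing $P$ by an iterate, we assume that $\beta$, the rays landing at $\beta$, all non-repelling periodic points and all periodic Fatou components are fixed. Let $O_\beta=\bigcup_{k\ge0}P^{-k}(\beta)$.

**Definition 5.1.** A *barrier* is a continuum $C\subset\widehat{\mathbb C}\setminus O_\beta$ containing $\infty$ such that

- the closure of $\bigcup_{k\ge0}P^k(C)$ meets $O_\beta$ at most in $\beta$;
- for some $t>0$, the set $C\cap\{0<G<t\}$ lies in finitely many external rays.

Finite unions and preimages of barriers are barriers. So are the sets $\{G\ge t\}\cup\{\infty\}$. Let $V(C)$ be the component of $\widehat{\mathbb C}\setminus C$ containing $\beta$. The *end* of $\beta$ is
$$\mathbf e=\bigcap_C\overline{V(C)},$$
where $C$ runs over all barriers. This is a directed intersection of continua, so $\mathbf e$ is a continuum in $K$. Since $P(V(P^{-1}(C)))\subset V(C)$, we have $P(\mathbf e)\subset\mathbf e$.

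**Theorem 5.2.** *We have $\mathbf e=\{\beta\}$. Hence there are barriers $C$ for which $V(C)$ is arbitrarily small.*

*Proof.* We exclude each object that Theorem 2.3 could produce.

**Case 1: a bounded attracting or parabolic invariant component $U$.** Choose two periodic points on $\partial U$, different from $\beta$ and from the point attracting $U$. Join them by a crosscut $\eta$ of $U$ whose ends are invariant arcs as in Section 2. Adding two external rays and $\infty$ gives a Jordan curve $\Gamma$.

The forward orbit of $\eta$ accumulates on $J$ only at the two cycles and, in the parabolic case, at the fixed point attracting $U$. So $\Gamma$ is a barrier. So is its union with any continuum in $U$ meeting $\eta$. It follows that $\mathbf e\cap U=\emptyset$.

Moreover, $\mathbf e$ lies on one closed side of $\Gamma$, and so does its hull. Thus $U$ is not contained in a hole of $\mathbf e$, and $\widehat{\mathbf e}\cap U=\emptyset$.

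**Case 2: an irrationally neutral fixed point $\alpha$.** Construct $H\ni\alpha$ as in §3.2 and $A$ as in Proposition 4.4. Let $C$ be given by Lemma 4.2 with $\ell=1$. By Propositions 4.3 and 4.4, $C$ is a barrier.

If $z\in V(C\cup P^{-1}(C))$, then $z$ and $P(z)$ both lie in $V(C)$. Every point of $\mathbf e$ is a limit of such points. By Lemma 4.2 and Proposition 4.4(2), $\mathbf e\cap H$ is therefore a finite set of precritical points. This set is forward invariant, and $H$ contains no periodic critical point. Hence $\mathbf e\cap H=\emptyset$.

Since $H$ meets $J$, it does not lie in a hole of $\mathbf e$. Thus $\alpha\notin\widehat{\mathbf e}$. If $\alpha$ has a Siegel disk, the union of $C$ with any closed invariant subdisk is a barrier. So $\mathbf e$ misses the Siegel disk.

Cases 1 and 2 show that $\mathbf e$ misses every periodic Fatou component. Hence $\mathbf e\subset J$. Suppose now that $\mathbf e$ is not a point.

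**Case 3: a repelling or parabolic fixed point $y$ at which no fixed ray lands.** Then $y\ne\beta$, and the rays landing at $y$ form a barrier together with $y$ and $\infty$. So $\mathbf e\setminus\{y\}$ lies in one open sector between these rays. Near $y$, the map $P$ sends each sector to a different one. Hence $y\notin\mathbf e$. As $y\in J$, also $y\notin\widehat{\mathbf e}$.

The three cases together contradict Theorem 2.3. $\square$

## 6. Backward stability

In this section we prove Theorem 1.3. Two reductions are immediate: backward stability at $P(x)$ implies it at $x$, and backward stability for an iterate implies it for $P$.

Suppose that it fails at $x\in J$. Then there are continua $Y_k$ meeting $J$, and integers $n_k\to\infty$, such that
$$P^{n_k}(Y_k)\to\{x\},\qquad Y_k\to Z,\qquad Z\text{ is not a point}.\tag{6.1}$$

### 6.1. Visits to a nice domain

A bounded simply connected domain $V$ is *nice* if $P^j(\partial V)\cap V=\emptyset$ for all $j\ge1$. If two pullbacks of $V$ meet, the one of larger order is contained in the other. The *return domains* are the components of the domain of the first return map to $V$.

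We use the usual first entry bound, as in [WYZ, §6]. Pull back a pullback $Y$ of $V$ along an orbit, up to the first entry of that orbit into $Y$. The resulting domains are pairwise disjoint, since an inclusion between two of them would give an earlier entry. So the degree is bounded in terms of $d$. The same then holds for the first return map on each return domain.

Call a critical point *active* if its orbit visits $V$ infinitely often. Call $V$ *well nested* if it is nice and each active critical point $c$ lies in two pullbacks $W_c\Subset W'_c$ of $V$.

**Proposition 6.1.** *Assume (6.1), and let $V\ni x$ be well nested. Then infinitely many of the continua $P^j(Z)$ lie in $V$. These continua lie in finitely many return domains.*

*Proof.* We first find $R$ such that, for large $k$, each $P^j(Y_k)$ with $j\le n_k$ has hyperbolic diameter at most $R$ in some pullback of $V$.

Write $T_i=P^{n_k-i}(Y_k)$, and fix $n\le n_k$. Let $i\le n$ be the largest index such that $T_i\subset W_c$ for some active $c$, and put $V_i=W'_c$. If there is no such index, put $i=0$ and $V_0=V$. In both cases $T_i$ has uniformly bounded hyperbolic diameter in $V_i$. For $i<l\le n$, let $V_l$ be the component of $P^{i-l}(V_i)$ containing $T_l$.

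Let $m$ exceed the orders of all the $W_c$, and all times at which the other critical points visit $V$. Suppose that $l-i\ge m$ and that $V_l$ contains a critical point $c'$. Then $c'$ is active and $V_l\subset W_{c'}$, contrary to the choice of $i$. So $P^{n-i}:V_n\to V_i$ has degree at most $d^m$, and (D2) gives $R$.

Next fix $j$ and a point $z\in Z\cap J$. Since $P^j(Z)$ is not a point, (D1) shows that the pullbacks just found for $P^j(Y_k)$ contain a fixed disk about $P^j(z)$, for large $k$. This disk contains an escaping point, so their orders are bounded. One pullback therefore occurs infinitely often. Passing to the limit, we obtain:

$(*)$ Every $P^j(Z)$ lies in a pullback of $V$, and has hyperbolic diameter at most $R$ there.

This proves the first assertion. It also shows that each $P^j(Z)$ lies in pullbacks of arbitrarily large order, and hence in every pullback that it meets. When it lies in $V$, its hyperbolic diameter in $V$ is at most $R$.

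Suppose that the orbit of $Z$ visits infinitely many return domains. Their orders are unbounded. For each of them, compose the first entry of $Z$ into it with the return to $V$. This gives maps $P^n:W\to V$ of bounded degree, with $Z\subset W$ and $n$ arbitrarily large. By $(*)$, (D2) and (D1), all these domains $W$ contain a fixed disk about $z$. This is impossible, since the disk contains an escaping point. $\square$

### 6.2. Preperiodic points

**Proposition 6.2.** *The map $P$ is backward stable at every non-periodic iterated preimage of a repelling or parabolic periodic point.*

*Proof.* We may assume the setting of Section 5, with $P(x)=\beta\ne x$. Choose a small closed disk $N$ about $\beta$ with $x\notin2N$. By linearization or the flower theorem, we may assume that any point other than $\beta$ whose orbit stays in $N$ has a neighborhood whose orbit stays in $2N$. In the repelling case there is no such point.

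Take a barrier $C$ with $V(C)\subset N$. Let $E$ be the closure of the forward orbit of $P^{-1}(C)$. It is a forward invariant continuum which contains $\infty$ but not $x$. Let $V$ be the component of its complement containing $x$. Then $V$ is nice, its pullbacks avoid $E$, and $P(V)\subset V(C)$.

By Theorem 5.2, $V$ can be made arbitrarily small. We take it so small that $\overline V\cap2N=\emptyset$, and that every active critical orbit accumulates at $x$.

**Claim.** *If $W_k$ are pullbacks of $V$ of positive order with $\operatorname{dist}(x,W_k)\to0$, then $\operatorname{diam}W_k\to0$.*

Points near $x$ take a long time to return to $V$, so the orders tend to infinity. For fixed $j\ge1$ and large $k$, the set $P^j(W_k)$ avoids $C$ and contains a point near $\beta$. It therefore lies in $N$.

If the claim fails, a subsequence of $\overline{P(W_k)}$ converges to a continuum containing a point $y\neq\beta$. The orbit of $y$ stays in $N$. So for large $k$, some point of $P(W_k)$ has its whole orbit in $2N$. But that orbit enters $V$. This proves the claim.

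Let $c$ be active. By the claim, some $P^j(c)$ lies in a return domain compactly contained in $V$. Pulling this pair back to $c$ shows that $V$ is well nested.

Now assume (6.1). Apply Proposition 6.1 to smaller and smaller domains $V$. It shows that the iterates of $Z$ come arbitrarily close to $x$. For a fixed $V$, they therefore visit return domains of unbounded order. This contradicts Proposition 6.1. $\square$

### 6.3. Boundary points with infinite orbit

**Proposition 6.3.** *Let $U$ be a bounded invariant attracting or parabolic component. Then $P$ is backward stable at every $x\in\partial U$ with infinite orbit.*

*Proof.* Fix a cycle $O\subset\partial U$ which does not attract $U$. In Steps 1 and 2, $y\in\partial U$ is any point with infinite orbit.

*Step 1: an arc about $y$.* Let $O_k=\partial U\cap P^{-k}(O)$, and let $I_k(y)$ be the component of $\partial U\setminus O_k$ containing $y$. These arcs shrink as $k\to\infty$. The orbit of $y$ has a limit point outside $O$. So there is $N$ such that the closure of $I_N(P^k(y))$ misses $O$ for infinitely many $k$.

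For such a $k$, put $I=I_{k+N}(y)$. Then $\overline I\cap O_k=\emptyset$, whereas $P^j(\partial I)\subset O_k$ for $j\ge N$. If $k$ is large, then also $P^j(\overline I)\cap\overline I=\emptyset$ for $1\le j<N$, since $y$ is not periodic. Thus
$$P^j(\partial I)\cap\overline I=\emptyset\qquad(j\ge1).\tag{6.2}$$

*Step 2: a wedge about $y$.* We use the Blaschke model of $P|_{\overline U}$. In the attracting case, put the fixed point at $0\in\mathbb D$, and call $-\log|\zeta|$ the *height* of $\zeta$. In the parabolic case, use the upper half-plane with the parabolic point at $\infty$, and let the height be $\operatorname{Im}\zeta$. By the lemmas of Schwarz and Julia, $P$ strictly increases finite heights in $U$.

Consider the box of height $t$ over $I$, with sides orthogonal to the circle. The iterates of its top avoid the closed box. The same is true of its sides if $t$ is small. Indeed, linearization at $O$ shows that an orbit starting on a side stays close to the orbit of $\partial I$ until it reaches a definite height, and (6.2) applies.

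Take the top and sides of the box, an external ray landing at each end of $I$, and an arc of $\{G=1\}$. They bound a Jordan domain $V$ containing $I$, which we call a *wedge*. A ray landing on $\partial U\setminus\overline I$ misses $\overline V$. Hence
$$P^j(\partial V)\cap\overline V=\emptyset\qquad(j\ge1).$$
So all return domains are compactly contained in $V$, and $V$ is well nested. Wedges over disjoint closed arcs are disjoint.

*Step 3: conclusion.* Assume (6.1), and take a wedge $V$ about $x$. By Proposition 6.1, an iterate of $Z$ does not escape under the first return map restricted to finitely many return domains. By Theorem 2.2, a further iterate lies in a continuum $L\subset K$ with $P^p(L)=L$, all of whose points visit $V$ infinitely often.

Orbits which meet $U$ or $O$ visit $V$ only finitely many times. So the continua $L,P(L),\dots,P^{p-1}(L)$ avoid the boundary of every wedge.

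Choose pairwise disjoint wedges about $x,P(x),\dots,P^p(x)$. Condition (6.1) holds at each of these points, with the same $Z$. By Proposition 6.1, each of the $p+1$ wedges meets one of the $p$ continua, and hence contains it. This is impossible. $\square$

Periodic points on $\partial U$ are repelling or parabolic. So Propositions 6.2 and 6.3 prove Theorem 1.3.

## 7. Proof of the main theorems

In this section we pass from backward stability to the shrinking of whole Fatou components.

**Lemma 7.1.** *Let $\psi_k:\mathbb D\to\mathbb C$ be uniformly bounded univalent maps with disjoint images. Suppose that for each $\zeta\in\partial\mathbb D$ and $\varepsilon>0$, there is a neighborhood $N$ of $\zeta$ such that $\operatorname{diam}\psi_k(N\cap\mathbb D)<\varepsilon$ for large $k$. Then $\operatorname{diam}\psi_k(\mathbb D)\to0$.*

*Proof.* The areas of the images tend to zero, so $\psi_k-\psi_k(0)\to0$ locally uniformly. Hence $|\psi_k-\psi_k(0)|<2\varepsilon$ on each $N\cap\mathbb D$ for large $k$. Finitely many of these neighborhoods cover $\partial\mathbb D$. $\square$

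### 7.1. Proof of Theorem 1.2

Assume first that $J$ is connected. Suppose that distinct non-Siegel components $U_k$ all have diameter greater than $\varepsilon$. Pass to an iterate and a subsequence, so that they are eventually mapped onto one bounded invariant component $U$. Only finitely many components contain critical points. So we may also assume that iterates of $P$ map every $U_k$ conformally onto one non-periodic component $U'$, with $P^s(U')=U$.

The boundary of $U'$ contains no periodic point $y$. Indeed, such a point would lie on $\partial U$. Near $y$, the map $P^s$ is injective, and it sends a neighborhood of $y$ in $\overline U$ onto a neighborhood of $P^s(y)$ in $\overline U$. So $P^{-s}(U)=U$ near $y$, which contradicts $U'\neq U$.

By Theorem 1.3, $P$ is backward stable at every point of $\partial U'$. Compose a Riemann map of $U'$, which is continuous on $\overline{\mathbb D}$, with the inverse branches $U'\to U_k$. Lemma 7.1 gives $\operatorname{diam}U_k\to0$, a contradiction.

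Now let $J$ be disconnected. By [Ze, Theorem 1.1], only finitely many components of $K$ have diameter greater than $\varepsilon$. Each is mapped onto a periodic component, which is the filled Julia set of a polynomial-like map. Straightening reduces the theorem to the connected case. $\square$

### 7.2. Proof of Theorem 1.1

Near the complement of its root basins, $f$ is quasiconformally conjugate to a Newton map which is postcritically finite in its root basins [WYZ, §2]. The domain of the conjugacy contains all but finitely many Fatou components. So we may assume that $f$ itself has this property. We use the following results on the puzzle and the ends of $f$ from [WYZ, §§5–8].

**(N1)** There are finitely many puzzle pieces of each depth. They are Jordan disks, any two are nested or disjoint, and those of a given depth contain all but finitely many components of the root basins. The ends partition the complement of the root basins, and $f$ maps ends onto ends. A continuum lying in a closed piece of every depth lies in an end.

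**(N2)** An end which is not a point is preperiodic and lies in an open piece of every depth. If it is periodic, it is the filled Julia set of a polynomial-like map $g=f^n:Q_1\to Q_0$ between puzzle pieces.

**(N3)** Every component of a root basin has locally connected boundary. The closure of an immediate root basin $B$ meets a non-degenerate periodic end in at most one point. Exactly one internal ray of $B$ lands at that point.

**Proposition 7.2.** *For each $\varepsilon>0$, only finitely many ends, and only finitely many components of the root basins, have diameter greater than $\varepsilon$.*

*Proof.* Otherwise there are distinct such sets $Y_k$ whose closures converge to a non-degenerate continuum $Z$. By (N1) and (N2), $Z$ lies in a preperiodic end $\mathbf e$. After applying an iterate and passing to a subsequence, we may assume that $\mathbf e$ is periodic and that $Y_k\ne\mathbf e$.

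Take $g$ as in (N2), and put $Q_m=g^{-m}(Q_0)$. The maps $g^m:Q_m\setminus\mathbf e\to Q_0\setminus\mathbf e$ are coverings, and the area of $Q_m\setminus\mathbf e$ tends to zero. Koebe's theorem therefore gives:

$(**)$ If $T\subset Q_0\setminus\mathbf e$ is a closed Jordan disk, the diameters of the components of $g^{-m}(T)$ tend to zero uniformly as $m\to\infty$.

Let $m_k$ be the largest integer with $Y_k\subset\overline{Q_{m_k+1}}$. Then $m_k\to\infty$, and $g^{m_k}(Y_k)$ lies in $\overline{Q_1}$ but not in $\overline{Q_2}$.

The pieces in $Q_1$ of the same depth as $Q_2$, other than $Q_2$, have closures in $Q_0\setminus\mathbf e$. By $(**)$, only finitely many of the sets $g^{m_k}(Y_k)$ lie in such pieces. So by (N1) and (N2), we may assume that they all equal one component $U'$ of a root basin.

Compose a Riemann map of $U'$ with the branches $g^{-m_k}:U'\to Y_k$. By (N3), the Riemann map is continuous on $\overline{\mathbb D}$. We check the hypothesis of Lemma 7.1 over each $y\in\partial U'$. If $y\notin\mathbf e$, it follows from $(**)$.

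Let $y\in\mathbf e$, and choose $s$ such that $B=f^s(U')$ is an immediate root basin. By (N3), $f^s(y)$ is periodic. Exactly one internal ray of $B$ lands at each point of its cycle, and these rays are periodic. It follows, as in §7.1, that $f^{-s}(B)=B$ near the cycle. Since $U'$ is bounded and $B$ is not, we have $U'\ne B$. Hence $y$ is not periodic.

Straighten $g$ to a polynomial. The internal rays give invariant arcs, so by the snail lemma the cycle reached by $y$ is repelling or parabolic for that polynomial. Theorem 1.3 shows that $g$ is backward stable at $y$.

Lemma 7.1 now gives $\operatorname{diam}Y_k\to0$, a contradiction. $\square$

A Fatou component outside the root basins meets no puzzle boundary, so it lies in a non-degenerate end. By Proposition 7.2, those of diameter greater than $\varepsilon$ lie in finitely many ends. Each of these ends is mapped onto a periodic one. By straightening and Theorem 1.2, it contains only finitely many non-Siegel components of diameter greater than $\varepsilon$. This proves the first assertion of Theorem 1.1.

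By (N3), Theorem 2.1 and straightening, every periodic non-Siegel component has locally connected boundary. So do its preimages. The Julia set is connected [Sh]. If there is no Siegel disk, Whyburn's criterion shows that it is locally connected. $\square$

### 7.3. Concluding remarks

1. *For every polynomial with connected Julia set, the impression of each rational external ray is a point.* It suffices to treat a ray landing at $\beta$, in the setting of Section 5. For each barrier $C$, a small neighborhood of the prime end of this ray misses $C$, and so lies in $V(C)$. Hence the impression is contained in $\mathbf e=\{\beta\}$. This was proved in [Ki] in the absence of irrationally neutral cycles.

2. We have not proved that the preimages of a Siegel disk shrink. By Theorem 1.1 and its proof, these components are the only possible obstruction: $J(f)$ is locally connected if and only if every Siegel disk of $f$ has locally connected boundary and its iterated preimages have diameters tending to zero.
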